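# On Sinai's factor theorem for non-singular transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an ergodic type III transformation has an i.i.d. factor if and only if the Poisson suspension of its Maharam extension has positive entropy, and that every i.i.d. shift is then a factor. This applies to all type III $K$-automorphisms. In type $\mathrm{II}_\infty$ the criterion is infinite Poisson entropy.

### 0.1. Introduction

A non-singular transformation $T$ of $(X,\mu)$ has an *i.i.d. factor* if, for some function $f$, the law of $(f\circ T^n)_{n\in\mathbb Z}$ is equivalent to the law of a non-constant i.i.d. sequence. For ergodic probability preserving $T$, Sinai's theorem [Sin] says that this happens exactly when the entropy is positive.

Type III transformations with the $K$-property were first built by Hamachi [Ham], and Kosloff [Kos] found one of type $\mathrm{III}_1$. Both are non-singular Bernoulli shifts. Kosloff and Soo [KS1, KS2, KS3] later constructed i.i.d. factors for classes of such shifts, using their product structure, and for totally dissipative systems. In [KS3] they point out that it is unclear which non-singular systems have i.i.d. factors, and how entropy should be defined for them.

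Several entropies are available. For infinite invariant measures there are those of Krengel [Kre] and Parry [Par], and Roy's Poisson entropy [Roy]. They agree for quasi-finite transformations [JMRR], but not in general [JR]. Silva and Thieullen [ST] introduced an entropy for type III.

In this work we answer the question for all ergodic invertible transformations of a non-atomic space. The deciding invariant is Poisson entropy. As a consequence, the $K$-property alone forces a type III transformation to have i.i.d. factors of infinite entropy.

The scheme of successively improving an approximate factor is Ornstein's [Orn]. We also use Marton's transportation inequality [Mar] and Austin's weak Pinsker theorem [Aus]. Step 2 of Lemma 5 adapts an argument from submodular optimization [CCPV].

### 0.2. Preliminaries

Throughout, $T$ is an invertible ergodic non-singular transformation of a standard non-atomic probability space $(X,\mu)$, with no invariant probability equivalent to $\mu$. Thus $T$ is conservative and aperiodic. We attach to it an infinite measure preserving system $(Z,m,S)$.

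- In type $\mathrm{II}_\infty$, we take $Z=X$, $S=T$, and an invariant measure $m\sim\mu$.
- In type III, we take the Maharam extension
$$Z=X\times\mathbb R,\qquad dm=e^s\,d\mu\,ds,\qquad S(x,s)=(Tx,\,s-\log T'(x)),$$
where $T'=d\mu\circ T/d\mu$.

Each $z\in Z$ lies over a point $x\in X$, and the points over $x$ form its *fibre*. Functions on $X$ are also regarded as functions on $Z$.

**Definition.** $h_P(T)$ is the Kolmogorov–Sinai entropy of the Poisson suspension of $(Z,m,S)$.

**Notation.** All processes and joinings are stationary and indexed by $\mathbb Z$. We write $H$ for Shannon entropy, $h(a\mid b)$ for the conditional entropy rate, and $\|\cdot\|$ for the total variation norm.

We use four known facts.

**(F1)** For finite alphabets, $h(a\mid b)$ is upper semicontinuous in the joint distribution. The rate $h(a)$ changes little if $a_0$ is changed with small probability.

**(F2)** Let $(c_n,w_n)$ be a countably valued process with $H(w_0)<\infty$, and let $p(c,\cdot)$ be probability vectors. Put
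$$D=-\mathbb E\log p(c_0,w_0)-h(w\mid c).$$
One can adjoin a process $w'$ whose coordinates are, given $c$, independent with laws $p(c_n,\cdot)$, such that $\mathbb P(w_0\ne w_0')\le\sqrt D$.

This is Marton's inequality [Mar], applied conditionally on $c$ to long windows and followed by averaging over shifts and a weak limit. In particular, an i.i.d. process joined to $c$ can be replaced by a copy independent of $c$, changing each symbol with probability at most $\sqrt{h(c)}$.

**(F3)** If a factor $\mathcal D$ equals its own relative Pinsker factor and $H(\zeta_0)<\infty$, then
$$H(\zeta_0\mid \zeta_{-k},\zeta_{-2k},\dots,\mathcal D)\to H(\zeta_0\mid\mathcal D)\qquad(k\to\infty).$$
This is the relative Rokhlin–Sinai theorem; see [Gla].

**(F4)** An ergodic finite-valued process generates the same system as a pair $(u,b)$ of independent finite-valued processes, with $b$ i.i.d. and $h(u)$ as small as we wish. This is [Aus] together with Krieger's generator theorem.

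### 0.3. The Poisson suspension

The points of a point process $\omega$ on $Z$ are called *particles*. A particle $z$ is at $S^nz$ at time $n$. An *observable* is a measurable map $\varphi$ from a set of finite measure to a finite set. Its *count process* records, at each time, the number of particles in each set $\{\varphi=a\}$. We use the same words for extensions of $Z$.

Neither $Z$ nor a measure preserving extension of it has an invariant set of finite positive measure, so their Poisson suspensions are ergodic.

For an $S$-invariant function $q\ge0$, let $\mathfrak h(q)$ be the entropy of the Poisson process with intensity $qm$. Let $O$ be the dyadic odometer, with Haar probability $|\cdot|$. The linearity in (c) below appears in [JMRR].

**Claim.**

(a) There are sets of arbitrarily small measure which meet almost every $S$-orbit.

(b) Let $K$ be $O$, or a finite set with trivial action. Consider an invariant point process on $Z\times K$ whose projection to $Z$ is simple and has intensity at most $tm$. It has zero entropy over that projection.

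(c) $\mathfrak h$ is countably additive and positively homogeneous.

(d) In type III, $h_P(T)\in\{0,\infty\}$. In either type, if $h_P(T)=\infty$ then $\mathfrak h(q)=\infty$ for every non-zero $q$.

*Proof.* In type III no graph $s=u(x)$ over a set of positive measure is $S$-invariant, since $e^u\mu$ would then be $T$-invariant.

(a) In type $\mathrm{II}_\infty$ any set of small positive measure works. In type III take $B\times(-\infty,0]$ with $\mu(B)>0$ small. The infimum of those $s$ for which the orbit of $(x,s)$ misses this set exceeds $-\infty$. Where it is finite it defines an invariant graph, so it is $+\infty$ almost everywhere.

(b) Take finite quotients $K_k$ separating the points of $K$, and sets $B_k$ as in (a) with $t\sum m(B_k)\log|K_k|<\epsilon$. Record the $K_k$-coordinate of every particle in $B_k$. Given the projection, these records have entropy below $\epsilon$, and their histories determine the process.

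(c) Two independent Poisson processes are a two-colouring of their superposition, so (b) gives finite additivity. Monotonicity and homogeneity follow. A countable superposition is a factor of the product, which gives countable additivity.

(d) In type $\mathrm{II}_\infty$, $q$ is constant. In type III it suffices to take $q=1_E$. Write $E-k$ for the translate of $E$ by $-k$ in $s$. By (c), $\mathfrak h(1_{E-k})=e^{-k}\mathfrak h(1_E)$.

The invariant set $E\setminus\bigcup_{k\ge1}(E-k)$ has disjoint integer translates, so its sections have Lebesgue measure at most one. It is null, for otherwise the least medians of its sections would form an invariant graph. Hence $\mathfrak h(1_E)\le \mathfrak h(1_E)/(e-1)$, and $\mathfrak h(1_E)\in\{0,\infty\}$.

If $m(E)>0$, the rational translates of $E$ cover $Z$ by ergodicity of $T$. So $\mathfrak h(1_E)=0$ implies $h_P(T)=0$. ∎

## 1. A Sinai factor theorem

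### 1.1. Statement of the main theorem

**Theorem 1.** *The following are equivalent.*

1. *$T$ has an i.i.d. factor.*
2. *$h_P(T)=\infty$.*
3. *For every $\epsilon>0$ there is $f:X\to[0,1]$ such that the $\mu$-law of $(f\circ T^n)_{n\in\mathbb Z}$ is equivalent to $\mathrm{Leb}^{\mathbb Z}$ and within $\epsilon$ of it in total variation.*

*If $T$ is of type III, these conditions are equivalent to $h_P(T)>0$.*

**Corollary 2.** *Let $T$ be of type III. Suppose that $T'$ is measurable with respect to a $\sigma$-algebra $\mathcal P$ with $T^{-1}\mathcal P\subsetneq\mathcal P$. Then every i.i.d. shift is a factor of $T$. In particular this holds for every type III $K$-automorphism in the sense of [ST].*

*Proof.* The $\sigma$-algebra $\mathcal P\otimes\mathcal B(\mathbb R)$ is $\sigma$-finite and strictly contains its preimage under $S$. So $S$ has positive Parry entropy. Poisson entropy dominates Parry entropy [JMRR], and Theorem 1 applies. ∎

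The corollary applies to the inverse of the shift of [Kos], with $\mathcal P$ generated by the non-positive coordinates.

**Remark.** By Theorem 1 and the entropy formula of [JMRR], an irreducible null recurrent Markov shift with stationary measure $(q_i)$ has an i.i.d. factor exactly when $-\sum q_ip_{ij}\log p_{ij}=\infty$.

Krengel's entropy cannot replace $h_P$ in general. By [AOW], a Bernoulli shift $\sigma$ has a speedup $y\mapsto\sigma^{p(y)}y$ isomorphic to an odometer. The tower of height $p$ over the speedup has zero Krengel entropy, yet $(y,j)\mapsto\sigma^jy$ maps it onto $\sigma$.

### 1.2. Labelings

Let $\Sigma$ be a finite alphabet, $Y=\Sigma^{\mathbb Z}$, $\sigma$ the shift, and $\nu$ an i.i.d. measure on $Y$.

**Definition.** A *labeling* of $Z$ is a measurable family of probabilities $\kappa_z$ on $Y$ with $\kappa_{Sz}=\sigma_*\kappa_z$. It is a labeling of $X$ if $\kappa_z$ depends only on $x$. It is *absolutely continuous* (a.c.) if, for each $\nu$-null set $E$, we have $\kappa_z(E)=0$ for almost every $z$.

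A function $f:X\to\Sigma$ defines the *deterministic* labeling $\kappa_x=\delta_{(f(T^nx))_n}$. Labelings of $X$ carry the compact metrizable weak$^*$ topology of the dual of $L^1(X,C(Y))$.

For a labeling $\kappa$ of $X$, let $\mathbb P_\kappa$ be the measure $d\mu(x)\,d\kappa_x(y)$. If $\kappa$ is a.c., the law of $y$ is $g\nu$, and we call $g$ the *density* of $\kappa$.

The main implication of Theorem 1 comes from iterating the next lemma.

**Lemma 3.** *Assume $h_P(T)=\infty$. Let $\kappa$ be an a.c. labeling of $X$ with density $g$, let $f_0$ be a finite-valued function on $X$, and let $\epsilon>0$. There are $f:X\to\Sigma$ and an a.c. labeling $\kappa'$ of $X$, with density $g'$, such that:*

(a) *$\|g'-g\|_1<\epsilon$;*

(b) *$\mathbb P_{\kappa'}(y_0\neq f(x))<\epsilon$;*

(c) *the $\mu$-law of $(f_0,f)$ is within $\epsilon$ of the $\mathbb P_\kappa$-law of $(f_0(x),y_0)$.*

**Sketch of the proof.** Entropy is available only in the Poisson suspension, so we pass there and back. Give every particle its own sequence of labels, sampled from $\kappa$, and watch a set of finite measure.

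At low intensity, the observed process can be joined to one i.i.d. sequence which agrees with most of the observed labels (Lemma 8). Infinite entropy lets us replace the random labels by a function $f$, with little change in distribution or entropy (Lemma 6). The joining survives this replacement in a sense strong enough to control the density (Lemma 7).

This settles type $\mathrm{II}_\infty$. In type III it treats only a bounded range of $s$. We glue translates of that range together (Lemma 10) and then average over $s$.

### 1.3. Extracting randomness from entropy

In this subsection $h_P(T)=\infty$.

**Lemma 4.** *Let $\omega$ be a Poisson process of intensity $tm$, defined on a probability preserving system, and let $\mathcal D$ be a factor of finite entropy. Almost surely $m_{\mathcal D}=\mathbb E[\omega\mid\mathcal D]$ gives zero mass to every fibre.*

*Proof.* Let $\eta$ be the part of $\omega$ lying on fibres charged by $m_{\mathcal D}$. Its intensity is $qm$ for an invariant function $0\le q\le t$. We show that $\mathfrak h(q)\le h(\mathcal D)$. Part (d) of the Claim then forces $q=0$.

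*Step 1: $\eta$ has zero entropy over $\mathcal D$.* Call $z$ *$(\delta,c)$-heavy* if the points of its fibre within distance $\delta$ of $z$ have $m_{\mathcal D}$-mass at least $c$. This property is preserved by the dynamics. For each $\delta$, almost every particle of $\eta$ is $(\delta,c)$-heavy for some $c>0$.

Let $B$ be the set from the proof of part (a) of the Claim, and $B^+$ its $2\delta$-neighbourhood along the fibres. Cut the fibres into intervals of length $\delta$; in type $\mathrm{II}_\infty$ these are points. At most $4m_{\mathcal D}(B^+)/c$ of the intervals contain a heavy point of $B$.

For each such interval, record whether it contains a heavy particle. Given $\mathcal D$, the record has entropy at most $(4\log 2)\,t\,m(B^+)/c$, which can be made arbitrarily small. Its history locates every heavy particle up to $\delta$.

A fibre carries at most one particle. Using all positive rational $\delta,c$, with entropies of arbitrarily small sum, we therefore recover $\eta$.

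*Step 2.* Take $n$ independent copies of the whole system, and give each particle an independent uniform colour in $\{1,\dots,n\}$. Let $\omega_i$ consist of the particles of colour $i$ from all the copies, and let $\eta_i\subset\omega_i$ consist of those coming from the copies of $\eta$. The $\omega_i$ are independent Poisson processes of intensity $tm$. By Step 1 and part (b) of the Claim, $(\eta_1,\dots,\eta_n)$ has entropy at most $n\,h(\mathcal D)$.

Fix two finite-valued functions of finitely many counts. Let $\zeta^i$ be the process obtained by applying the first to $\eta_i$, and $F^i$ the process obtained by applying the second to $\omega_i$. Independence gives
$$n\,h(\mathcal D)\ge h(\zeta^1,\dots,\zeta^n)\ge\sum_i\big[h(F^i)-h(F^i\mid\zeta^i)\big].$$
By symmetry, $h(F^1)-h(F^1\mid \zeta^1)\le h(\mathcal D)$.

The pair $(\eta_1,\omega_1-\eta_1)$ is a superposition of $n$ independent $1/n$-thinnings. As $n\to\infty$, its counts converge in law to those of independent Poisson processes with intensities $qm$ and $(t-q)m$. By (F1), the limit satisfies
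$$h(\zeta)-h(\zeta\mid F)=h(F)-h(F\mid\zeta)\le h(\mathcal D).$$
As $F$ is refined, $h(\zeta\mid F)\to0$ by part (b) of the Claim. The supremum over $\zeta$ gives $\mathfrak h(q)\le h(\mathcal D)$. ∎

The next lemma imitates independent marks by a function. Fix a Borel linear order on $Z$, and write $[M]=\{1,\dots,M\}$.

**Lemma 5.** *Let $\varphi$ be an observable with domain $A$, and let $t,\epsilon>0$ and $M\ge2$. For $v:X\times O\to[M]$, consider the Poisson process on $Z\times O$ with intensity $tm\otimes\mathrm{Haar}$. List in order the particles over $A$ at time $n$, and let $c_n$ and $w_n$ be the lists of their values of $\varphi$ and $v$. Then $v$ can be chosen so that*
$$h(w\mid c)\ge t\,m(A)\log M-\epsilon.$$

*Proof.* *Step 1: one odometer shared by all particles.* Fix $t'>0$, $M'\ge2$ and $\beta\in(0,1)$, and put
$$a=(1-\beta)\,t'm(A)\log M'.$$
Let $\omega$ be Poisson with intensity $t'm$, and choose a single $o\in O$ independently. Let $N_n$ be the number of particles in $A$ at time $n$.

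For $U\subset O$ and $v:X\times U\to[M']$, let $w^U_n$ be the list of values $v(\cdot,o+n)$ of these particles if $o+n\in U$, and blank otherwise. Call $(U,v)$ *good* if
$$h(w^U\mid o,N)\ge a|U|.$$
Increasing unions of good pairs are good. So some good pair has no good extension to a set of larger measure. We claim that $|U|=1$ for this pair.

Suppose not, and let $\mathcal D$ be the relative Pinsker factor over $(o,N,w^U)$. It has finite entropy. Given $\mathcal D$, take two independent copies of the list of $X$-coordinates in $A$ at time $0$. By Lemma 4 their $2N_0$ entries are almost surely distinct.

Choose $v':X\to[M']$ at random, with independent uniform values on the cells of a finite partition. Refine the partition so as to separate points. Given $\mathcal D$, the probability that the two lists have the same $v'$-values, averaged over $v'$, tends to $(M')^{-N_0}$.

The entropy of a probability vector $p$ is at least $-\log\sum p_i^2$. Jensen's inequality and Fatou's lemma therefore give a function $v'$ with
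$$H(\zeta_0\mid\mathcal D)>a(1-|U|),$$
where $\zeta_n$ is the list of $v'$-values when $o+n\notin U$ and is blank otherwise.

By (F3), the strict inequality persists when we also condition on $\zeta_{-k},\zeta_{-2k},\dots$, for a large power of two $k$. Split this conditional entropy according to the residue of $o$ modulo $k$. Some residue class $I$ contributes more than $a|I\setminus U|$, and in particular $|I\setminus U|>0$.

That contribution is the entropy rate, given $\mathcal D$, of the process $\zeta$ retained only when $o+n\in I$. Extending $v$ by $v'$ on $I\setminus U$ thus gives a larger good pair, a contradiction.

*Step 2: an inequality.* Let $V$ be a finite set of non-negative integer vectors. For $\lambda\in[0,\infty)^V$, let $\Phi(\lambda)$ be the entropy of $\sum_{e\in V}P_e\,e$, where the $P_e$ are independent Poisson variables with means $\lambda_e$. We claim that, for a bounded random $\lambda$ with mean $\bar\lambda$ and any $\alpha>0$,
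$$\mathbb E\,\Phi(\lambda)\le(1+1/\alpha)\,\Phi(\alpha\bar\lambda).\tag{1.1}$$

We may assume that every $\bar\lambda_e>0$. For independent random vectors,
$$H(P+Q+R)-H(P+Q)\le H(P+R)-H(P).$$
So $\Phi$ is increasing with decreasing increments, and hence concave in each coordinate. If $\Phi_e$ denotes its right partial derivatives at $\alpha\bar\lambda$, then
$$\Phi(\lambda)\le\Phi(\alpha\bar\lambda+\lambda)\le\Phi(\alpha\bar\lambda)+\sum_e\lambda_e\Phi_e,\qquad \alpha\sum_e\bar\lambda_e\Phi_e\le\Phi(\alpha\bar\lambda).$$
Taking expectations proves (1.1).

*Step 3: independent odometers.* Use Step 1 with $t'=t/\alpha$ and $M'=M^k$. Over a finite window of times, the count process of $v$ is a sum as in Step 2. Each particle contributes the vector recording when it is in $A$ and with which value.

With a shared odometer, the intensities $\lambda$ of these vectors depend on $o$. With independent odometers and intensity $t$, they equal $\alpha\bar\lambda$. The counts determine the list up to $N_0!$ orderings. Hence (1.1) gives, for independent odometers,
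$$h(w\mid c)\ge\frac{\alpha}{1+\alpha}\big(a-\mathbb E\log N_0!\big)-H(c_0)\ge\frac{1-\beta}{1+\alpha}\,k\,t\,m(A)\log M-C,$$
where $C$ does not depend on $k$.

Write $[M']=[M]^k$. By subadditivity, one of the $k$ coordinates of $v$ carries at least a $1/k$ share of this entropy. Take $\alpha,\beta$ small and then $k$ large. ∎

Fix $t>0$ and an observable $\varphi$ with domain $A$. Given a labeling $\kappa$ of $X$, attach to each particle $z$ of a Poisson process $\omega$ of intensity $tm$ an independent sequence $y$ with law $\kappa_z$. Define
$$\xi^\kappa_n=(\varphi(S^nz),y_n)$$
if $z$ is the only particle in $A$ at time $n$, and let $\xi_n^\kappa$ be blank if there is not exactly one such particle. This is an ergodic finite-valued process.

**Lemma 6.** *There are functions $f_k:X\to\Sigma$ such that $\xi^{f_k}\to\xi^\kappa$ in distribution and $\liminf h(\xi^{f_k})\ge h(\xi^\kappa)$.*

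*Proof.* Put
$$I(\kappa)=h(\xi^\kappa)-h(\xi^\kappa\mid\omega)=\sup_F\big[h(F)-h(F\mid\xi^\kappa)\big],$$
where $F$ ranges over the processes given by finite-valued functions of finitely many counts of $\omega$. The joint law of $(F,\xi^\kappa)$ is weak$^*$ continuous in $\kappa$. So $I$ is lower semicontinuous by (F1). We approximate $\kappa$ in three steps.

*Step 1: independent blocks.* For $B\subset X$ of positive measure, cut each orbit at its visits to $B$. Let $\kappa^B_x$ be the product of the marginals of $\kappa_x$ on the resulting intervals. By non-singularity, $\kappa^B\to\kappa$ as $\mu(B)\to0$.

Replacing a law by a product of its marginals does not decrease entropy, so $h(\xi^{\kappa^B}\mid\omega)\ge h(\xi^\kappa\mid\omega)$. Together with the semicontinuity of $I$, this gives
$$\liminf h(\xi^{\kappa^B})\ge h(\xi^\kappa).$$
It therefore suffices to treat $\kappa=\kappa^B$.

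*Step 2: replacing the noise by an odometer.* Let $r$ be the return time to $B$. For $z$ over $B$, let $n(z)$ count the visits of the column $z,\dots,S^{r(x)-1}z$ to $A$. Then $\int n\,dm=m(A)$, so $\hat A=\{n>0\}$ has finite measure. Mishandling the column of $z$ with probability $e(z)$ changes $\xi_0$ with probability at most $t\int ne\,dm$.

By dominated convergence, the following two simplifications therefore change $\xi_0$ with arbitrarily small probability.

- The word placed on the column of $x\in B$ is $\Gamma(x,j)\in\Sigma^{r(x)}$, where $j$ is an independent uniform mark in $[M]$ and $M$ is large.
- We count only columns starting in the domain of an observable $\hat\varphi$. This domain is most of $\hat A$, and $\hat\varphi$ determines $r$, the function $\Gamma(x,\cdot)$, the visits to $A$ and the values of $\varphi$ there.

The simplified process is a finite-range function of the lists of $\hat\varphi$-values and marks. Apply Lemma 5 to $\hat\varphi$, and then (F2). The marks can be replaced by the values of a function $v(x,o)$, changing each list with arbitrarily small probability.

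Now give each particle a uniform $o\in O$, and place the word $\Gamma(T^nx,v(T^nx,o+n))$ on the column starting at each visit $T^nx\in B$. This defines a labeling $\kappa^\circ$ of $X$. The process $\xi^{\kappa^\circ}$ can be joined to $\xi^\kappa$ with arbitrarily few disagreements, so it is close to $\xi^\kappa$ in distribution and entropy. By part (b) of the Claim,
$$I(\kappa^\circ)=h(\xi^{\kappa^\circ}).$$

*Step 3: deterministic labelings are weak$^*$ dense.* As above, any labeling is a limit of labelings which place independent words $\Gamma(x,j)$ on columns. Replace the mark at $x$ by $j(x)$, where $j$ has independent uniform values on the cells of a finite partition.

Refine the partition so as to separate points. Since $T$ is aperiodic and $\mu$ is non-atomic, the integral of any test function against the resulting deterministic labeling has mean tending to the desired value and variance tending to zero. This proves density.

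Finally take $f_k\to\kappa^\circ$. Then $\liminf h(\xi^{f_k})\ge I(\kappa^\circ)=h(\xi^{\kappa^\circ})$. A diagonal choice finishes the proof. ∎

### 1.4. Joinings with an i.i.d. sequence

Weak convergence of joinings does not preserve absolute continuity of labelings. The next lemma supplies norm convergence.

**Lemma 7.** *Let $\xi$ be an ergodic finite-valued process. Suppose $\xi^k\to\xi$ in distribution and $\liminf h(\xi^k)\ge h(\xi)$. For every joining of $\xi$ with $y\sim\nu$ there are joinings of $\xi^k$ with $y$ such that, for each symbol $a$,*
$$\mathbb P(\xi^k_0=a\mid y)\to\mathbb P(\xi_0=a\mid y)\quad\text{in }L^2(\nu).$$

*Proof.* Let $\mathcal G$ be the set of norm limits of the vectors $(\mathbb P(\xi_0^k=a\mid y))_a$, over all sequences of joinings. It is convex and norm closed, hence weakly closed. So it suffices to approximate the given joining weakly by joinings whose vectors lie in $\mathcal G$.

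Write $\xi\cong(u,b)$ as in (F4). We first find similar coordinates for $\xi^k$. Approximate $u$ and $b$ by sliding block codes of $\xi$, and apply these codes to $\xi^k$, improving them slowly with $k$. This gives
$$(\xi^k,u^k,\tilde b^k)\to(\xi,u,b)$$
in distribution. By (F1),
$$h(\tilde b^k\mid u^k)=h(\xi^k)-h(u^k)-h(\xi^k\mid u^k,\tilde b^k)$$
has lower limit at least $h(\xi)-h(u)=H(b_0)$.

By (F2) we can replace $\tilde b^k$ by a process $b^k$ which has exactly the law of $b$ and is independent of $u^k$. The convergence $(\xi^k,u^k,b^k)\to(\xi,u,b)$ still holds.

Next we modify the given joining. By (F2), we can make $y$ independent of $u$ by changing its symbols with probability at most $\sqrt{h(u)}$, which is as small as we wish.

Cut $\mathbb Z$ into intervals of length $l$, with an independent uniform phase. Given $u$, resample $(b,y)$ independently on the intervals, each time from its conditional law given the $u$-word on that interval. Each of $b$ and $y$ remains i.i.d. and independent of $u$. As $l\to\infty$, these block joinings converge weakly to the joining before resampling.

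It remains to see that the vector of a block joining lies in $\mathcal G$. Apply the same rule with $u^k$ in place of $u$, using the product law for words that do not occur in $u$. This joins $(u^k,b^k)$ with $y$, and $y$ is independent of $u^k$ and the phase. Adjoin $\xi^k$ relatively independently.

For a cylinder function $\Psi$, the function $\mathbb E[\Psi(u^k,b^k)\mid y]$ is obtained by integrating a fixed cylinder function of $(u^k,y)$ over the law of $u^k$. It therefore converges uniformly to $\mathbb E[\Psi(u,b)\mid y]$.

Choose $\Psi(u,b)$ close to $1_{\{\xi_0=a\}}$ in $L^2$. Then $\Psi(u^k,b^k)$ is asymptotically as close to $1_{\{\xi^k_0=a\}}$. The required convergence follows. ∎

Let $\kappa$ be an a.c. labeling of $Z$, and let $\lambda$ be the invariant measure $dm(z)\,d\kappa_z(y)$ on $Z\times Y$. Absolute continuity gives a disintegration
$$\lambda=\int m_y\,d\nu(y),$$
where the $m_y$ are equivariant $\sigma$-finite measures on $Z\times\{y\}$.

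A *tag* is a map $\ell:Z\times Y\to\Sigma$. It will always be either $f(x)$ or the coordinate $y_0$. For $A\subset Z$ with $0<m(A)<\infty$, put
$$r_A(y)=\frac{m_y\big((A\times Y)\cap\{\ell=y_0\}\big)}{m(A)}.$$
This is the density of $y$ as seen from $A$, counting only the points whose tag is correct.

Let $\gamma\ge0$ be a function of the coordinates in $[-R,R]$, and put $L=(2R+1)\max\gamma$. The *defect* relative to $\gamma$ is
$$\Delta_A(\kappa,\ell)=\int(\gamma-r_A)_+\,d\nu.$$

A *realization at intensity $t$* is a stationary pair $(y,N)$ with the following properties. The sequence $y$ has law $\nu$. The random set function $N$ is finitely additive, takes non-negative integer values, and has mean $t\lambda$. It is defined on a countable invariant generating ring of sets of finite measure, chosen to contain all the sets we use. Put
$$C_A=\frac{N\big((A\times Y)\cap\{\ell=y_0\}\big)}{t\,m(A)},$$
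where $y_0$ is now the symbol of the common sequence $y$.

Such a pair defines an a.c. labeling $\kappa'$ of $Z$ by
$$\int_B\kappa'_z(E)\,dm=t^{-1}\,\mathbb E\big[N(B\times Y)\,1_E(y)\big].\tag{1.2}$$
Indeed, for each cylinder $E$ the right side is additive in $B$ and at most $m(B)$, so it has a density. These densities are additive in $E$ and have total mass one. If $\ell=f(x)$, the function $r_A$ of $(\kappa',f)$ is $\mathbb E[C_A\mid y]$. The same formula applies to any joining of $y$ with a Poisson process on $Z$.

Let $\psi(s)=(1+s)\log(1+s)-s\log s$. This is the largest entropy of a non-negative integer variable with mean at most $s$.

**Lemma 8.** *Let $\varphi$ be an observable on $Z\times Y$, let $t>0$, and put $\delta^2=\sum_a\psi(t\lambda(\varphi=a))$. There is a realization at intensity $t$ in which the count process of $\varphi$ has the same law as for the Poisson process of intensity $t\lambda$, and in which, for all $A$ and $\gamma$ as above,*
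$$\mathbb E\big(\gamma(y)-\mathbb E[C_A\mid y]\big)_+\le\Delta_A(\kappa,\ell)+L\delta,\tag{1.3}$$
$$\mathbb E\big(\gamma(y)-C_A\big)_+\le\Delta_A(\kappa,\ell)+L\delta+\sqrt{L/(t\,m(A))}.\tag{1.4}$$

*Proof.* Start with $y\sim\nu$ and fix $n$. We add point processes $\omega^1,\dots,\omega^n$ on $Z\times Y$, each of intensity $t\lambda/n$, one at a time.

Before step $i$, the count process of $\varphi$ for $\omega^1+\dots+\omega^{i-1}$ has entropy at most $\delta^2$. By (F2), adjoin $y^i\sim\nu$ which is independent of that count process and satisfies $\mathbb P(y_0^i\ne y_0)\le\delta$. Given everything so far, let $\omega^i$ be Poisson with intensity $(t/n)m_{y^i}$. Put $N=\sum_i\omega^i$.

Each new count process is independent of the sum of the earlier ones. Thus, for a finite non-negative linear combination $\chi$ of translates of the indicators of $\{\varphi=a\}$,
$$\mathbb E\,e^{-N(\chi)}=\Big(\int e^{-(t/n)\,m_y(1-e^{-\chi})}\,d\nu\Big)^n\longrightarrow e^{-t\lambda(1-e^{-\chi})}.$$
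So the count process converges to the Poisson one.

To estimate $C_A$, put
$$a_i=\min(r_A,\gamma)(y^i)\cdot1\{y^i=y\text{ on }[-R,R]\},\qquad \bar a=\frac1n\sum_i a_i.$$
Then $0\le a_i\le\gamma(y)$ and $\mathbb E(\gamma(y)-\bar a)\le\Delta_A+L\delta$.

By thinning, the contribution of $\omega^i$ to $t\,m(A)C_A$ dominates a variable which is conditionally Poisson with mean $t\,m(A)a_i/n$. Hence $C_A\ge\bar a+W$, where $W$ is a sum of martingale differences with
$$\mathbb E[W\mid y]=0,\qquad \mathbb EW^2\le L/(t\,m(A)).$$
This proves (1.3) and (1.4) for every $n$.

For a set $E$ of finite measure, the variables $N(E)$ are uniformly integrable in $n$. To see this, truncate $m_y(E)$ at a large constant. The part below the cut-off contributes a bounded second moment, and the rest has small mean.

Take a subsequential limit in law of $(y,N)$. It still has mean $t\lambda$, and (1.4) passes to the limit. So does (1.3), because its left side is the supremum of $\mathbb E[\chi(y)(\gamma(y)-C_A)]$ over continuous $0\le\chi\le1$. ∎

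**Lemma 9.** *Assume $h_P(T)=\infty$. Let $\kappa,f_0,\epsilon$ be as in Lemma 3. Let $A_1,\dots,A_J\subset Z$ be disjoint sets of finite positive measure, each with a cylinder function $\gamma_j\ge0$. There are $f:X\to\Sigma$ and an a.c. labeling $\kappa'$ of $Z$ such that, for every $j$,*
$$\Delta_{A_j}(\kappa',f)<\Delta_{A_j}(\kappa,y_0)+\epsilon,$$
*and, under $m(\cdot\mid A_j)$, the law of $(f_0,f)$ is within $\epsilon$ of the law of $(f_0,y_0)$ given by $\kappa$.*

*Proof.* Let $A=\bigcup A_j$, and let $\varphi=(j,f_0)$ on $A_j$. Apply Lemma 8 with the observable $(\varphi,y_0)$ and the tag $y_0$. Since $\xi^\kappa$ is a function of the count process, we obtain a joining of $\xi^\kappa$ with $y$.

Let $C_j^\circ$ equal $1/(t\,m(A_j))$ when $\xi_0$ has first entry $j$ and last entry $y_0$, and zero otherwise. Then $C_j^\circ\le C_{A_j}$. The difference comes from particles which are not alone in $A$, and its mean is at most $t\,m(A)$. Since $\delta\to0$ as $t\to0$, (1.3) lets us fix $t$ so that
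$$\int\big(\gamma_j-\mathbb E[C_j^\circ\mid y]\big)_+d\nu<\Delta_{A_j}(\kappa,y_0)+\epsilon\qquad\text{for all }j.$$

By Lemmas 6 and 7, the same inequalities hold for a joining of $\xi^f$ with $y$, where $\xi^f$ is as close to $\xi^\kappa$ in distribution as we wish. Extend this joining to the whole Poisson process, and define $\kappa'$ by (1.2). Its function $r_{A_j}$ is at least $\mathbb E[C_j^\circ\mid y]$, which proves the first assertion.

The second follows from the closeness of the laws of $\xi_0^f$ and $\xi_0^\kappa$, because
$$\mathbb P\big(\xi^f_0=(j,a,b)\big)=te^{-tm(A)}\,m\big(A_j\cap\{f_0=a,\ f=b\}\big),$$
with the analogous formula for $\kappa$. ∎

### 1.5. Gluing levels of the Maharam extension

In this subsection $T$ is of type III. Fix $\tau>0$ and a cylinder function $\gamma\ge0$. Let $A_j=X\times[j\tau,(j+1)\tau)$, and write $\Delta_j$ for $\Delta_{A_j}$.

The measures $m(A_j)$ grow exponentially. At a suitable intensity the low levels therefore carry almost no entropy, while the high levels contain enough particles for their counts to concentrate. This lets us combine two labelings.

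**Lemma 10.** *There is $C=C(\tau,\gamma,|\Sigma|)$ with the following property. Let $f:X\to\Sigma$, and let $\kappa^-,\kappa^+$ be a.c. labelings of $Z$. Let $J^-,J^+$ be finite sets of integers with $\max J^-+2G\le\min J^+$, where $G\in\mathbb N$. Then some a.c. labeling $\kappa'$ of $Z$ satisfies*
$$\Delta_j(\kappa',f)\le\Delta_j(\kappa^\pm,f)+Ce^{-\tau G/4}\qquad(j\in J^\pm).$$

*Proof.* Let $t=1/m(A_{\max J^-+G})$, and let $\varphi=(j,f)$ on $A_j$ for $j\in J^-$. Since $\psi(s)=O(\sqrt s)$ on $[0,1]$, the quantity $\delta$ of Lemma 8 satisfies
$$\delta^2\le|\Sigma|\sum_{k\ge G}\psi(e^{-\tau k})=O(e^{-\tau G/2}).$$

Apply Lemma 8 to both labelings, with this observable and the tag $f$. We obtain $(y^\pm,N^\pm)$. Because $\varphi$ depends only on $z$, the two count processes $\xi^\pm$ have the same Poisson law.

By (F2), adjoin $\tilde y^\pm\sim\nu$, independent of $\xi^\pm$, with $\mathbb P(\tilde y_0^\pm\ne y_0^\pm)\le\delta$. The pairs $(\xi^\pm,\tilde y^\pm)$ have the same law. Join the two systems relatively independently over this pair. Then
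$$\xi^+=\xi^-,\qquad \mathbb P(y^+_0\ne y^-_0)\le2\delta.$$
Define $\kappa'$ by (1.2) from the pair $(y^-,N^+)$.

For $j\in J^-$, the variable $C_{A_j}$ depends only on $y^-$ and the common count process. So (1.3) for $\kappa^-$ gives
$$\Delta_j(\kappa',f)\le\Delta_j(\kappa^-,f)+L\delta.$$

For $j\in J^+$ we have $t\,m(A_j)\ge e^{\tau G}$. Replacing $y^+$ by $y^-$ changes the left side of (1.4) by at most $2L\delta$. Jensen's inequality then gives
$$\Delta_j(\kappa',f)\le\Delta_j(\kappa^+,f)+3L\delta+\sqrt L\,e^{-\tau G/2}.\qquad∎$$

### 1.6. The proof of the main theorem

*Proof of Lemma 3.* For a family of probabilities $\kappa'_x$ and a function $f$, put
$$\rho(E)=\mathbb P_{\kappa'}(y\in E,\ y_0=f(x)).$$
Suppose that $\|(g\nu-\rho)_+\|\le\beta$. Then $\mathbb P_{\kappa'}(y_0\ne f(x))\le\beta$, and the law of $y$ is within $2\beta$ of $g\nu$. So for (a) and (b) it suffices to make this quantity small.

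*Type $\mathrm{II}_\infty$.* Approximate $\mu$ in total variation by a convex combination of measures $m(\cdot\mid A_j)$, with the $A_j$ disjoint. For $(\kappa,y_0)$, the function $r_{A_j}$ is the density of $y$ under $m(\cdot\mid A_j)$. Choose $\gamma_j$ close to it in $L^1$. Apply Lemma 9 and average over $j$. This makes $\|(g\nu-\rho)_+\|$ arbitrarily small and also gives (c).

*Type III.* Let $\beta>0$ be small, put $\tau=\beta$, and choose $\gamma$ with $\|\gamma-g\|_1<\beta$. On each level $A_j$ the law of $x$ is $\mu$, so $\Delta_j(\kappa,y_0)<\beta$ for all $j$.

With $C$ from Lemma 10, choose first $G$ and then $J$ so that
$$C\sum_{k\ge0}e^{-\tau(G+k)/4}<\beta,\qquad \frac{2G+2}{J}<\beta.$$
Apply Lemma 9 to $A_0,\dots,A_{J-1}$. We get a function $f$ satisfying (c), and a labeling $\kappa^0$ of $Z$ with $\Delta_j(\kappa^0,f)<2\beta$ for $0\le j<J$. From now on $f$ is fixed.

Put $n_0=J$ and $n_{k+1}=2n_k+2(G+k)$. Translations in $s$ commute with $S$, leave $f$ unchanged and multiply $m$ by constants. So translating a labeling by a multiple of $\tau$ just shifts its sequence of defects.

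Use Lemma 10 to glue $\kappa^k$ to its translate by $n_k+2(G+k)$ levels, and call the result $\kappa^{k+1}$. By induction there is a set $J_k\subset[0,n_k)$ of $2^kJ$ indices with
$$\Delta_j(\kappa^k,f)<3\beta\qquad(j\in J_k).$$
Since $n_k\le2^k(J+2G+2)$, we have $|J_k|\ge(1-\beta)n_k$.

Now average over the fibres:
$$\bar\kappa^k_x=\frac1{\tau n_k}\int_0^{\tau n_k}\kappa^k_{(x,s)}\,ds.$$
These families satisfy
$$\|\bar\kappa^k_{Tx}-\sigma_*\bar\kappa^k_x\|\le\frac{2|\log T'(x)|}{\tau n_k}\to0.$$
Hence any weak$^*$ limit point $\bar\kappa$ is a labeling of $X$.

On each level, normalized Lebesgue measure in $s$ dominates $e^{-\tau}$ times the normalized measure $e^s\,ds$. So the measure $\rho_k$ of $(\bar\kappa^k,f)$ satisfies
$$\rho_k\ge\frac{e^{-\tau}}{n_k}\sum_{j\in J_k}r_{A_j}\,\nu,$$
where $r_{A_j}$ refers to $(\kappa^k,f)$. It follows that $\|(g\nu-\rho_k)_+\|\le6\beta$. By weak lower semicontinuity, the same bound holds for $\bar\kappa$.

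The law of $y$ under $\bar\kappa$ may have a $\nu$-singular part, of mass at most $12\beta$. This part is carried by a $\sigma$-invariant $\nu$-null set $E$. The function $\bar\kappa_x(E)$ is $T$-invariant, hence constant. Therefore $\kappa'_x=\bar\kappa_x(\cdot\mid Y\setminus E)$ is an a.c. labeling of $X$. It satisfies (a) and (b) when $\beta$ is small enough. ∎

*Proof of Theorem 1.* The last assertion is part (d) of the Claim, and $(3)\Rightarrow(1)$ is immediate.

$(2)\Rightarrow(3)$. Choose $\epsilon_k>0$ with $\sum\epsilon_k<\epsilon$. We construct a.c. labelings $\kappa_k$ of $X$ over the uniform alphabets $\{0,1\}^k$, with densities $g_k$, and functions $f_k:X\to\{0,1\}^k$ such that
$$\mathbb P_{\kappa_k}(y_0\ne f_k(x))<\epsilon_k.$$
Start from the one-letter alphabet, with $g_0=1$.

Given $\kappa_k$, append an independent fair bit to each label. This leaves the density unchanged. Apply Lemma 3 with the function $f_k$ and tolerance $\epsilon_{k+1}$. Then $\|g_{k+1}-g_k\|_1<\epsilon_{k+1}$. By (c), the first $k$ bits of $f_{k+1}$ agree with $f_k$ outside a set of measure $\epsilon_k+\epsilon_{k+1}$.

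So $f_k$ converges almost everywhere, bit by bit, to some $f:X\to\{0,1\}^{\mathbb N}$. Also $g_k\to g$ in $L^1(\nu)$, where $\nu$ is now the fair measure on $(\{0,1\}^{\mathbb N})^{\mathbb Z}$, and $\|g-1\|_1<\epsilon$.

By non-singularity, $\mathbb P_{\kappa_k}(y_n\ne f_k(T^nx))\to0$ for each fixed $n$. Testing on cylinders shows that the law of $(f\circ T^n)_n$ is $g\nu$. This law is quasi-invariant under the shift, so $\{g>0\}$ is invariant. It has full measure by ergodicity of $\nu$. Binary expansion gives (3).

$(1)\Rightarrow(2)$. Passing to a further factor, we may assume that $f:X\to\{0,1\}$ defines an a.c. labeling for $\nu=(p_0,p_1)^{\mathbb Z}$, with $0<p_0<1$. Put $c=\min_a\log(1/p_a)>0$.

Let $A\subset Z$ have finite positive measure. Apply Lemma 8 with $f|_A$ as the observable and $f$ as the tag. Here $\int r_A\,d\nu=1$. Choosing $\gamma$ close to $r_A$ in (1.3) shows that $\mathbb EC_A\to1$ as $t\to0$.

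Let $\xi_n$ be the value of $f$ at the unique particle in $A$ at time $n$, and blank if there is not exactly one. In the resulting joining,
$$\mathbb P(\xi_0=a)=t\,m(A\cap\{f=a\})+o(t),\qquad \mathbb P(\xi_0=a,\ y_0\ne a)=o(t).$$
Write the mutual information of $\xi_0$ and $y_0$ as an average of relative entropies, and drop the non-negative term of the blank symbol. This gives
$$H(y_0)-H(y_0\mid\xi_0)\ge c\,t\,m(A)-o(t).$$

By part (c) of the Claim,
$$t\,h_P(T)\ge h(\xi)\ge h(y)-h(y\mid\xi)\ge H(y_0)-H(y_0\mid\xi_0).$$
Letting $t\to0$ gives $h_P(T)\ge c\,m(A)$. Since $m(A)$ can be arbitrarily large, $h_P(T)=\infty$. ∎
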